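\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title{On terminal singularities and the convergence of singular series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the systems of integral forms whose Hardy--Littlewood singular series converges absolutely. They are the systems that cut out a complete intersection with $\Q$-factorial terminal singularities. For these the series converges with a power saving, uniformly in all lower order terms. As a consequence, forms of degrees $d_1,\dots,d_R\geq2$ have a uniformly convergent singular series as soon as their singular locus has codimension at least $\max(5,d_1+\dots+d_R+2)$ in the ambient space. This bound is optimal, and it extends the classical range in Waring's problem to all systems.
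\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $f=(f_1,\dots,f_R)$ be a system of integral polynomials in $n>R$ variables. Put
\[
h_f(m):=\frac{\#\{x\in(\Z/m\Z)^n: f(x)=0\}}{m^{n-R}},\qquad
S_f(q,a):=q^{-n}\sum_{x\bmod q}e^{2\pi i\,a\cdot f(x)/q}.
\]
The \emph{singular series} of $f$ is
\[
\mathfrak S(f):=\sum_{q\geq1}A_f(q),\qquad
A_f(q):=\sum_{\substack{a\in(\Z/q\Z)^R\\ \gcd(a,q)=1}}S_f(q,a).
\]
Both $h_f$ and $A_f$ are multiplicative, and orthogonality of characters gives
\begin{equation}\label{eq:hA}
h_f(m)=\sum_{q\mid m}A_f(q).
\end{equation}
The major arcs of the circle method produce the partial sums of $\mathfrak S(f)$. One therefore needs $\sum_q|A_f(q)|$ to converge, preferably at a rate that does not depend on the integers being represented.

For Waring's problem $f=x_1^d+\dots+x_n^d-y$, the series is bounded uniformly in $y$ when $n\geq\max(5,d+2)$ (see \cite[Theorem 4.3]{Vau}). For general forms, the known conditions require many more variables. In this paper we find the exact condition.

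\subsection{Related work}

The usual approach is to estimate each $S_f(q,a)$ separately. Consider one polynomial of degree $d$ whose leading form has a singular locus of dimension $\sigma$. Birch \cite{Bir} obtained convergence for $n-\sigma>(d-1)2^d$, together with a version for systems. Systems of differing degrees were treated by Browning and Heath-Brown \cite{BHB}. Nguyen's bounds \cite{Ngu} give convergence for $n-\sigma>4(d-1)$; see also \cite{Ngu26}. Igusa's conjecture on exponential sums \cite{Igu}, in the form proposed by Cluckers and Nguyen \cite{CN}, leads to $n-\sigma>2d$. This approach cannot go further, since the larger series $\sum_q\sum_a|S_f(q,a)|$ diverges for a sum of $2d$ $d$-th powers.

A second line of work relates the number of solutions modulo prime powers to singularities. We will use the following theorem of Glazer, which completed a result of Aizenbud and Avni \cite{AA18}.

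\begin{thm}[{\cite[Theorem 4.4]{Gla}}]\label{thm:Gla}
Let $Y$ be a $\Z$-scheme of finite type with $Y_\Q$ an equidimensional local complete intersection. Suppose that for almost every prime $p$ the ratio $\#Y(\Z/p^k\Z)/p^{k\dim Y_\Q}$ is bounded in $k$. Then $Y_{\overline\Q}$ is reduced with rational singularities.
\end{thm}

There are relative estimates in the opposite direction. Below, $J_m$ denotes the $m$-th jet functor.

\begin{defn}[\cite{AA16,CGH}]
A morphism $\varphi$ of smooth complex varieties is \emph{(FRS)} if it is flat, with reduced fibers that have rational singularities. It is \emph{$2$-smooth} if for every $m\geq0$ the morphism $J_m(\varphi)$ is flat, and each of its fibers is smooth outside a subset of codimension at least $2$.
\end{defn}

\begin{thm}[{\cite[Theorem 3.4]{AA16}, \cite[Theorems A and B]{CGH}}]\label{thm:CGH}
Let $\varphi:\A^M_\Z\to\A^{M'}_\Z$ be a morphism, and let $y$ range over $\Z^{M'}$.
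\begin{enumerate}
\item[a)] If $\varphi_\C$ is (FRS), then there is $C$ such that $h_{\varphi-y}(p^k)\leq C$ for all $y$, all primes $p$ and all $k\geq1$.
\item[b)] If $\varphi_\C$ is $2$-smooth, then there is $C$ such that $|h_{\varphi-y}(p^k)-h_{\varphi-y}(p)|\leq Cp^{-2}$ for all $y$, all sufficiently large $p$ and all $k\geq1$.
\end{enumerate}
\end{thm}

In part a), the large primes are covered by \cite{CGH} and each remaining prime by \cite{AA16}.

\subsection{Main results}

Fix forms $F=(F_1,\dots,F_R)$ in $\Z[x_1,\dots,x_n]$ of degrees $d_i\geq2$, and put
\[
D:=d_1+\dots+d_R,\qquad e:=n-R\geq1.
\]
Let $X\subseteq\A^n_\C$ be the scheme $F=0$, and let $\Sigma\subseteq X$ be the locus where $dF$ has rank less than $R$. Let $\cP$ be the affine space over $\Z$ of all systems $f$ with $\deg(f_i-F_i)<d_i$ for every $i$.

\begin{thm}\label{thm:main}
The following conditions are equivalent.
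\begin{enumerate}
\item[i)] The function $m\mapsto h_F(m)$ is bounded on the positive integers.
\item[ii)] The singular series $\mathfrak S(F)$ converges absolutely.
\item[iii)] There is $\delta>0$ such that $\displaystyle\sum_{q\geq1}q^\delta\sup_{f\in\cP(\Z)}|A_f(q)|<\infty$.
\item[iv)] $X$ is a normal variety of dimension $n-R$ with $\Q$-factorial terminal singularities.
\end{enumerate}
\end{thm}

Condition iii) has several consequences. Uniformly in $f\in\cP(\Z)$, we have
\[
\sum_{q\leq Q}A_f(q)=\mathfrak S(f)+O(Q^{-\delta}),
\]
and the congruence $f\equiv0\pmod m$ has $O(m^{n-R})$ solutions, with no factor $m^\epsilon$. Also, $F$ pushes the Haar measure of $\widehat\Z^n$ forward to a measure on $\widehat\Z^R$ with continuous density.

Condition iv) can be checked numerically.

\begin{cor}\label{cor:main}
If $n-\dim\Sigma\geq\max(5,D+2)$, then the conditions of Theorem \ref{thm:main} hold. For every choice of the degrees and of $\dim\Sigma$, they fail for some system with $n-\dim\Sigma=\max(5,D+2)-1$.
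\end{cor}

\begin{rem*}
For one form, the corollary replaces the $2d+1$ variables required by Igusa's approach with $\max(5,d+2)$. The gain comes from cancellation in the sum over $a$. We claim no new bound for an individual sum $S_f(q,a)$.
\end{rem*}

To prove i) $\Rightarrow$ iv), we first deduce from Theorem \ref{thm:Gla} that $X$ has rational singularities. We then show that a failure of terminality or of $\Q$-factoriality makes $h_F(p^k)$ exceed $1$ by about $1/p$ or more, for a fixed $k$ and a positive proportion of the primes. The role of divisor classes and crepant divisors in such Euler factors is familiar from the work of Batyrev and Tschinkel \cite{BT}.

For iv) $\Rightarrow$ iii) we bound $A_f(p^k)$ in three ranges. When $k\geq2$ is bounded, Theorem \ref{thm:CGH} b) applies to the universal family over $\cP$. When $k=1$, we must beat the Lang--Weil estimate by a factor of $p$ for every $f$ at once. We do so by carrying the $\Q$-factoriality of $X$ over to the cohomology of all the varieties $f=0$. When $k$ is large, we need decay in $k$ that is uniform in both $p$ and $f$. This requires only rational singularities.

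\begin{thm}\label{thm:decay}
Suppose that $X$ is reduced of dimension $n-R$ and has rational singularities. Then there are $C>0$ and an integer $N\geq2$ such that
\[
|A_f(p^k)|\leq Cp^{N-k/N}
\]
for all $f\in\cP(\Z)$, all primes $p$ and all $k\geq2$.
\end{thm}

We prove Theorem \ref{thm:decay} by adding $N-1$ variables and one equation, in such a way that boundedness for the new system gives decay for the old one.

\section{Preliminaries}

All schemes in this section are over $\C$, unless we say otherwise.

\subsection{Jet schemes}

Let $Y\subseteq\A^M$ be a connected scheme of pure dimension $s$, defined by $M-s$ equations, and let $\Sing Y$ be its non-smooth locus. For a closed set $Z\subseteq Y$, write $J_m(Y)_Z$ for the set of $m$-jets based in $Z$. Over $Y\setminus\Sing Y$, the scheme $J_m(Y)$ is smooth of dimension $(m+1)s$. The jet criteria of Musta\c t\u a \cite{Mus} and Ein--Musta\c t\u a \cite{EM} can be stated as follows.

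\begin{prop}\label{prop:jets}
\leavevmode
\begin{enumerate}
\item $Y$ is reduced with rational singularities if and only if $\dim J_m(Y)_{\Sing Y}\leq(m+1)s-1$ for all $m\geq0$. In this case each $J_m(Y)$ is irreducible of dimension $(m+1)s$.
\item $Y$ is normal and terminal if and only if $\dim J_m(Y)_{\Sing Y}\leq(m+1)s-2$ for all $m\geq0$.
\end{enumerate}
\end{prop}

The tangent space at a singular point has dimension at least $s+1$. Hence the case $m=1$ of (2) shows that a terminal $Y$ has $\dim\Sing Y\leq s-3$.

\begin{lem}\label{lem:contact}
Suppose that $Y$ is reduced with rational singularities, and let $G$ be a polynomial that does not vanish identically on $Y$. There is $c>0$ such that for all $1\leq b\leq k$, the condition $\ord G\geq b$ has codimension at least $cb$ in $J_{k-1}(Y)$.
\end{lem}

\begin{proof}
Put $r=M-s$. Take a log resolution of $(\A^M,Y,G)$ with divisors $E_i$. Let $\nu_i$ be the log discrepancy of $E_i$, and let $a_i$ and $b_i$ be the orders along $E_i$ of the ideal of $Y$ and of $G$. By \cite{ELM}, the arcs of $\A^M$ of order at least $k$ along $Y$ and at least $b$ along $G$ form a set of codimension
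\begin{equation}\label{eq:ELM}
\min\Big\{\sum l_i\nu_i:\ l_i\in\Z_{\geq0},\ \bigcap_{l_i>0}E_i\neq\emptyset,\ \sum l_ia_i\geq k,\ \sum l_ib_i\geq b\Big\}.
\end{equation}
Suppose $a_i>0$. The scheme $J_{a_i-1}(Y)$ is irreducible of codimension $ra_i$, and its generic jet is based outside $\{G=0\}$. Taking $l$ to be the $i$-th unit vector in \eqref{eq:ELM}, we get $\nu_i\geq ra_i$, with strict inequality if $b_i>0$. The same holds trivially if $a_i=0$. So there is $c>0$ with $\nu_i\geq ra_i+cb_i$ for all $i$. Then \eqref{eq:ELM} is at least $rk+cb$, while $J_{k-1}(Y)$ has codimension $rk$.
\end{proof}

\subsection{The universal family}

Call a morphism of affine spaces \emph{conical} if it is equivariant for linear $\mathbb G_m$-actions with positive weights. If $\varphi$ is conical, then so is each $J_m(\varphi)$. The next lemma is standard; compare the degeneration arguments in \cite{AA16,CN}.

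\begin{lem}\label{lem:conical}
Let $\varphi:\A^M\to\A^{M'}$ be conical.
\begin{enumerate}
\item If $Z\subseteq\A^M$ is closed and invariant, then $\dim(Z\cap\varphi^{-1}(y))\leq\dim(Z\cap\varphi^{-1}(0))$ for all $y$.
\item If $\varphi^{-1}(0)$ is reduced of dimension $M-M'$ with rational singularities, then $\varphi$ is (FRS).
\item If moreover $\varphi^{-1}(0)$ is terminal, then $\varphi$ is $2$-smooth.
\end{enumerate}
\end{lem}

\begin{proof}
Every non-empty closed invariant subset of $\A^M$ contains $0$. Applying this to the loci where the local fiber dimension of $\varphi|_Z$ is at least a given number proves (1).

Under the hypothesis of (2), all non-empty fibers have dimension $M-M'$ by (1), so $\varphi$ is flat. By Elkik's theorem \cite{Elk}, the points at which the fiber is reduced with rational singularities form an open set. This set is invariant and contains $0$, so it is all of $\A^M$.

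For (3), the zero fiber of $J_m(\varphi)$ is $J_m(\varphi^{-1}(0))$, which has the expected dimension. Hence $J_m(\varphi)$ is flat. It is smooth outside the set $Z$ of jets based at critical points of $\varphi$. By (1) and Proposition \ref{prop:jets}(2), the set $Z$ has codimension at least $2$ in every fiber.
\end{proof}

Let $\cX:=\{(x,f)\in\A^n\times\cP:f(x)=0\}$, and let $\Phi:\cX\to\cP$ be the projection. Its fiber $X_f$ is the scheme $f=0$. Solving for the constant terms of the $f_i$ shows that $\cX$ is an affine space over $\Z$. Give the $x_j$ weight $1$, and give the coefficient in $f_i$ of a monomial of degree $l<d_i$ the weight $d_i-l$. Then $\Phi$ is conical, with zero fiber $X$.

\subsection{Cones with rational singularities}\label{sec:cones}

Suppose that $X$ is reduced of dimension $e$ with rational singularities. Being normal and connected, it is irreducible. It is singular at $0$, so $e\geq2$. Let $V\subseteq\PP^{n-1}$ be the projectivization of $X$, and $V^\circ$ its smooth locus. Choose a projective resolution $\widetilde V\to V$ that is an isomorphism over $V^\circ$, such that $\widetilde V\setminus V^\circ$ is a divisor. Let $b$ be the number of components of this divisor, and put $\rho:=\dim H^2(\widetilde V,\Q)$.

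\begin{lem}\label{lem:cone}
We have $H^1(\widetilde V,\Q)=0$, and $H^2(\widetilde V,\Q)$ is spanned by classes of divisors. The group $\Cl(X)$ has rank $r:=\rho-b-1$, and $X$ is $\Q$-factorial if and only if $r=0$.
\end{lem}

\begin{proof}
For $k\geq\max d_i$, the set $J_{k-1}(X)_0$ is cut out by $n+\sum(k-d_i)$ equations. Its codimension in $J_{k-1}(\A^n)$ exceeds $Rk$ by Proposition \ref{prop:jets}(1), so $n>D$. The Koszul complex then gives $H^i(V,\mathcal O_V)=0$ for $i>0$. Since $X\setminus0$ is a $\mathbb G_m$-bundle over $V$, the variety $V$ has rational singularities. Therefore $H^i(\widetilde V,\mathcal O)=0$ for $i>0$. The first two claims follow from Hodge theory and the exponential sequence, which also shows that $\operatorname{Pic}(\widetilde V)$ has rank $\rho$.

The $b$ exceptional divisors are linearly independent, so $\Cl(V)$ has rank $\rho-b$. Finally, $\Cl(X)$ is the quotient of $\Cl(V)$ by the hyperplane class, and it coincides with the local class group at the vertex.
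\end{proof}

\section{Uniform decay modulo prime powers}

In this section we prove Theorem \ref{thm:decay}, and we keep its hypothesis throughout. Since $X$ is generically smooth, some $R\times R$ minor of $dF$ does not vanish identically on $X$. Let $g=g(x,f)$ be the corresponding minor of $df$. As a function on $\cX$, it has weight $D-R>0$. Define
\[
B_f(p^k):=p^{kR}\vol\{x\in\Z_p^n:\ f(x)\equiv0,\ g(x,f)^3\equiv0\pmod{p^k}\}.
\]

\begin{lem}\label{lem:hensel}
For $k\geq2$ we have $|A_f(p^k)|\leq B_f(p^k)+B_f(p^{k-1})$.
\end{lem}

\begin{proof}
By \eqref{eq:hA},
\begin{equation}\label{eq:int}
A_f(p^k)=\int_{\Z_p^n}\Big(p^{kR}\,1_{p^k\mid f(x)}-p^{(k-1)R}\,1_{p^{k-1}\mid f(x)}\Big)\,dx.
\end{equation}
Let $x$ be a point where $g$ has valuation $j$, and let $J$ be the corresponding $R\times R$ submatrix of $df(x)$. Vary the $R$ coordinates belonging to $J$ by $p^{j+1}z$ with $z\in\Z_p^R$, and keep the others fixed. Then $f$ becomes
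\[
f(x)+p^{j+1}J\big(z+p^{j+1}J^{-1}T(z)\big)
\]
for an integral polynomial map $T$. The matrix $p^{j+1}J^{-1}$ is divisible by $p$, so the expression in parentheses is a measure preserving bijection of $\Z_p^R$. Moreover, $p^{j+1}J\Z_p^R\supseteq p^{2j+1}\Z_p^R$.

The valuation of $g$ is constant on the ball $x+p^{j+1}\Z_p^n$. Hence $f$ pushes the Haar measure of this ball to a measure invariant under $p^{2j+1}\Z_p^R$. If $2j+1\leq k-1$, the ball contributes $0$ to \eqref{eq:int}. At all remaining points $2j\geq k-1$, which implies $3j\geq k$ because $j$ is an integer and $k\geq2$. The lemma follows.
\end{proof}

\subsection{An auxiliary morphism}

Let $c$ be given by Lemma \ref{lem:contact} for $Y=X$ and $G=g(x,F)^3$. Fix an integer $N\geq2$ with $cN>1$, and put $Q(u):=u_1^N+\dots+u_{N-1}^N$. Consider
\[
\Psi:\cX\times\A^{N-1}\longrightarrow\cP\times\A^1,\qquad\Psi(x,f,u):=\big(f,\ g(x,f)^3+Q(u)\big).
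\]

\begin{lem}\label{lem:Psi}
The morphism $\Psi_\C$ is (FRS).
\end{lem}

\begin{proof}
Multiply all the previous weights by $N$, and give the $u_i$ weight $3(D-R)$. Then $\Psi$ is conical. Its zero fiber $Y$ is a connected hypersurface in $X\times\A^{N-1}$. By Lemma \ref{lem:conical}(2) and Proposition \ref{prop:jets}(1), it suffices to show that $J_{k-1}(Y)_{\Sing Y}$ has codimension greater than $k$ in $J_{k-1}(X)\times J_{k-1}(\A^{N-1})$, for every $k\geq1$.

We sort the jets $(\gamma,u)$ by $a:=\min_i\ord u_i\in\{0,\dots,k\}$. Note that $Q$ is a smooth morphism away from $0$.

\emph{Case $a=0$.} A jet based in $\Sing Y$ must have $\gamma(0)\in\Sigma$, which is a condition of positive codimension on $\gamma$. For fixed $\gamma$, the equation of $Y$ imposes $k$ conditions on $u$. So the codimension exceeds $k$.

\emph{Case $0<aN<k$.} Write $u=t^aw$ with $w(0)\neq0$. The equation of $Y$ forces $\ord G(\gamma)\geq aN$. For fixed $\gamma$, it prescribes $Q(w)$ modulo $t^{k-aN}$, which imposes $k-aN$ conditions on $w$. By Lemma \ref{lem:contact}, the codimension is at least
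\[
(N-1)a+caN+(k-aN)=k+a(cN-1)>k.
\]

\emph{Case $aN\geq k$.} Here $Q(u)=0$, so $\ord G(\gamma)\geq k$. The codimension is at least $(N-1)k/N+ck>k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:decay}}

Apply Theorem \ref{thm:CGH} a) to $\Psi$ at the point $(f,0)$. It gives a constant $C$, independent of $f$, $p$ and $k$, such that
\[
p^{k(R+1)}\vol\{(x,u)\in\Z_p^{n+N-1}:\ f(x)\equiv0,\ g(x,f)^3+Q(u)\equiv0\pmod{p^k}\}\leq C.
\]
Restrict to those $u$ that are divisible by $p^{\lceil k/N\rceil}$. They satisfy $Q(u)\equiv0\pmod{p^k}$, and they have volume at least $p^{-(N-1)(k/N+1)}$. Hence
\[
B_f(p^k)\leq Cp^{N-1-k/N}\qquad(k\geq1).
\]
Lemma \ref{lem:hensel} now gives $|A_f(p^k)|\leq2Cp^{N-k/N}$. \qed

\section{Proof of the main theorem}

The implication iii) $\Rightarrow$ ii) is obvious, and ii) $\Rightarrow$ i) follows from \eqref{eq:hA}. We prove i) $\Rightarrow$ iv) in Section \ref{sec:nec} and iv) $\Rightarrow$ iii) in Section \ref{sec:suf}. The corollary is deduced in Section \ref{sec:cor}.

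\subsection{Boundedness implies $\Q$-factorial terminal singularities}\label{sec:nec}

Assume that $h_F$ is bounded.

\smallskip
\textbf{Step 1:} \emph{$X$ has rational singularities.} Every component of $X$ has dimension at least $e$. By the Lang--Weil estimate, a component of larger dimension would make $h_F(p)$ unbounded along the primes that split completely in its field of definition. So $X$ is a complete intersection of pure dimension $e$. By Theorem \ref{thm:Gla}, it is reduced with rational singularities, and Section \ref{sec:cones} applies.

\smallskip
\textbf{Step 2:} \emph{Counting the smooth points.} Take the resolution $\widetilde V$ to be defined over $\Q$. Choose a number field $K$ over which the $b$ boundary components are defined, as well as a set of divisors spanning $H^2(\widetilde V,\Q)$. Let $p$ be a large prime that splits completely in $K$, and put $v=e-1$. By Lemma \ref{lem:cone}, Poincar\'e duality and Deligne's theorem \cite{Del80},
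\[
\#\widetilde V(\F_p)=p^v+\rho p^{v-1}+O(p^{v-3/2}).
\]
The boundary has $bp^{v-1}+O(p^{v-3/2})$ points. Therefore
\begin{equation}\label{eq:smooth}
\#(X\setminus\Sigma)(\F_p)=(p-1)\,\#V^\circ(\F_p)=p^e\Big(1+\frac rp+O(p^{-3/2})\Big),
\end{equation}
where $r\geq0$ is the rank of $\Cl(X)$.

\smallskip
\textbf{Step 3:} \emph{Taking the product over the primes.} For fixed $k$ and all large $p$, the system $F$ has equally many solutions over $\Z/p^k\Z$ and over $\F_p[t]/(t^k)$ (see \cite[Section 3]{AA18}). Together with \eqref{eq:smooth}, this gives
\[
h_F(p^k)=1+\frac rp+\frac{\#J_{k-1}(X)_\Sigma(\F_p)}{p^{ke}}+O(p^{-3/2}).
\]
If $X$ is not $\Q$-factorial, then $r\geq1$ by Lemma \ref{lem:cone}. If $X$ is not terminal, then by Proposition \ref{prop:jets} some $J_{k-1}(X)_\Sigma$ has a component of dimension $ke-1$. We may enlarge $K$ so that this component is defined over $K$.

In either case there is a fixed $k$ such that $h_F(p^k)\geq1+1/(2p)$ for all large $p$ that split completely in $K$. The sum of $1/p$ over these primes diverges. As $h_F$ is multiplicative, it is unbounded, which is a contradiction. \qed

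\subsection{$\Q$-factorial terminal singularities imply convergence}\label{sec:suf}

Assume iv). In particular $X$ has rational singularities. Since $0\in\Sigma$ and $\dim\Sigma\leq e-3$, we have $e\geq3$ and $\dim\Sing V\leq e-4$.

\subsubsection{The cohomology of the fibers}

We use the Lefschetz theorem for quasi-projective varieties \cite[Part II, 1.2]{GM} in the following form. Let $Y$ be a smooth connected locally closed subvariety of a projective space, and let $L$ be a generic linear subspace with $\dim(Y\cap L)=2$. Then $H^i(Y,\Q)\to H^i(Y\cap L,\Q)$ is injective for $i\leq2$.

The same conclusion holds for every $L$ of this dimension that is transversal to $Y$ and misses $\overline Y\setminus Y$. Indeed, such subspaces form a connected open subset of the Grassmannian. The sections form a smooth proper family over this subset, so the kernel of restriction does not depend on $L$.

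\begin{lem}\label{lem:coh}
For every $f\in\cP(\C)$, the scheme $X_f$ is irreducible of dimension $e$, and
\[
H_c^{2e-1}(X_f,\Q)=H_c^{2e-2}(X_f,\Q)=0.
\]
\end{lem}

\begin{proof}
All cohomology has coefficients in $\Q$. Let $W\subseteq\PP^n$ be defined by the homogenizations of the $f_i$. Its scheme-theoretic intersection with the hyperplane at infinity is $V$. So $W$ is a complete intersection of dimension $e$ that is smooth along $V^\circ$. It follows that $\dim\Sing W\leq e-3$. Hence $W$ is normal, and since it is connected, it is irreducible. Put
\[
W^\circ:=W\setminus(\Sing W\cup\Sing V),\qquad U:=W^\circ\setminus V^\circ.
\]
Then $U$ is the smooth locus of $X_f$.

Let $L$ be a generic subspace of codimension $e-3$ in the hyperplane at infinity. Then $S:=V\cap L$ is a smooth complete intersection surface contained in $V^\circ$, and so $H^1(S)=0$. Viewed in $\PP^n$, the subspace $L$ is transversal to $W^\circ$ and misses $W\setminus W^\circ$. By the Lefschetz theorem, both $H^i(V^\circ)$ and $H^i(W^\circ)$ inject into $H^i(S)$ for $i\leq2$. Thus
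\[
H^1(W^\circ)=H^1(V^\circ)=0,\qquad H^2(W^\circ)\hookrightarrow H^2(V^\circ)\hookrightarrow H^2(S).
\]
In particular, $H^2(V^\circ)$ is pure of weight $2$, so it is the image of $H^2(\widetilde V)$ by \cite[Corollaire 3.2.17]{Del71}. By Lemma \ref{lem:cone}, it is spanned by classes of divisors. Since $X$ is $\Q$-factorial, it is spanned by the hyperplane class. Consequently $H^2(W^\circ)$ is spanned by the class of $V^\circ$, which is non-zero because it restricts to an ample class on $S$.

So the middle map in the Gysin sequence
\[
H^1(W^\circ)\to H^1(U)\to H^0(V^\circ)\to H^2(W^\circ)\to H^2(U)\to H^1(V^\circ)
\]
is an isomorphism, and $H^1(U)=H^2(U)=0$. By duality, $H_c^{2e-1}(U)=H_c^{2e-2}(U)=0$. These groups are unchanged when $U$ is replaced by $X_f$, since $\dim(X_f\setminus U)\leq e-3$.
\end{proof}

\begin{prop}\label{prop:small}
There are $C$ and $p_0$ such that for all $p>p_0$ and all $f\in\cP(\Z)$,
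\[
|A_f(p)|\leq Cp^{-3/2},\qquad|A_f(p^k)|\leq Cp^{-2}\quad(k\geq2).
\]
\end{prop}

\begin{proof}
Fix a prime $\ell$. The sheaves $R^i\Phi_!\Q_\ell$ on $\cP_{\Z[1/\ell]}$ are constructible, so their stalks have bounded rank. The points whose geometric fiber violates the $\ell$-adic version of Lemma \ref{lem:coh} form a constructible set. This set misses $\cP_\Q$, so it lies over finitely many primes. For every other $p\neq\ell$, the trace formula and \cite{Del80} give
\[
\#X_f(\F_p)=p^e+O(p^{e-3/2})
\]
uniformly in $f$. Since $A_f(p)=h_f(p)-1$, this is the first estimate.

By Lemma \ref{lem:conical}(3), the morphism $\Phi_\C$ is $2$-smooth. As $A_f(p^k)=h_f(p^k)-h_f(p^{k-1})$, the second estimate follows from Theorem \ref{thm:CGH} b).
\end{proof}

\subsubsection{Summation over all moduli}

Let $N$ be as in Theorem \ref{thm:decay}, and put
\[
\delta:=\frac1{8N^2},\qquad\alpha(q):=q^\delta\sup_{f\in\cP(\Z)}|A_f(q)|.
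\]
For coprime $q,q'$ we have $\alpha(qq')\leq\alpha(q)\alpha(q')$. Hence $\sum_q\alpha(q)\leq\prod_p\big(1+\sum_{k\geq1}\alpha(p^k)\big)$, and it suffices to show that $\sum_p\sum_{k\geq1}\alpha(p^k)$ converges.

If $k\geq4N^2$, then $N\leq k/(4N)$ and $k\delta\leq k/(4N)$. Theorem \ref{thm:decay} gives $\alpha(p^k)\leq Cp^{-k/(2N)}$ for every prime $p$. The sum over these $k$ is $O(p^{-2N})$.

If $k<4N^2$ and $p>p_0$, then Proposition \ref{prop:small} gives $\alpha(p^k)\leq Cp^{-3/2+\delta}$, which is summable over $p$. Only finitely many pairs $(p,k)$ remain. This proves iii) and completes the proof of Theorem \ref{thm:main}. \qed

\subsection{Proof of Corollary \ref{cor:main}}\label{sec:cor}

Put $\sigma:=\dim\Sigma$. Since all $d_i\geq2$, the hypothesis implies $n-\sigma\geq R+4$, that is, $\sigma\leq e-4$. So no component of $X$ lies in $\Sigma$, and $X$ is a complete intersection of dimension $e$ that is smooth in codimension $3$. By Grothendieck's theorem \cite[XI, 3.14]{SGA2}, its local rings are factorial.

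To see that $X$ is terminal, we cut down to an isolated singularity, as is done for log canonical thresholds in \cite{dFEM}. Let $X'$ be the intersection of $X$ with a generic linear subspace of codimension $\sigma$. By Bertini's theorem, $X'$ is the cone over a smooth complete intersection in $\PP^{n-\sigma-1}$. Blowing up the vertex resolves $X'$, with discrepancy $n-\sigma-D-1\geq1$. Hence $X'$ is terminal, and Proposition \ref{prop:jets}(2) gives
\[
\dim J_m(X')_0\leq(m+1)(e-\sigma)-2.
\]
The set $J_m(X')_0$ is cut out of the cone $J_m(X)_0$ by $m\sigma$ linear equations. So $\dim J_m(X)_0\leq(m+1)e-\sigma-2$. By Lemma \ref{lem:conical}(1), applied to the projection $J_m(\A^n)\to\A^n$, every fiber of $J_m(X)\to X$ satisfies the same bound. Therefore $\dim J_m(X)_\Sigma\leq(m+1)e-2$, and $X$ is terminal.

Finally we prove optimality. If $D\geq3$, take the cone over a smooth complete intersection of the given degrees in $D+1$ variables. The blow-up of its vertex has discrepancy $0$, so the cone is not terminal. If $D=2$, take $x_1x_2-x_3x_4$, whose zero locus has class group $\Z$. In both cases iv) fails, so $h_F$ is unbounded. Adding $\sigma$ unused variables leaves $h_F$ unchanged and gives $\dim\Sigma=\sigma$. \qed

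\end{document}
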